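\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{nul}{}[section]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{rmk}[nul]{Remark}
\newtheorem{cnstr}[nul]{Construction}
\newtheorem{qst}{Question}
\theoremstyle{plain}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem{cor}[nul]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cnj*}{Conjecture}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title{Polynomial nilpotence at every chromatic height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nilpotence theorem gives the $E_\infty$-page of the Adams-Novikov spectral sequence a sublinear vanishing curve. Heuristics related to the telescope conjecture led Hopkins and Smith to conjecture that this curve grows like a square root. We prove a power-saving bound for periodic homotopy, at all primes $p$ and all heights $h$: in a finite spectrum of type $h$, a $v_h$-periodic class in stem $t$ has filtration $O(t^{1-\varepsilon})$, where $\varepsilon>0$ depends only on $p$ and $h$. Consequently, the nilpotence theorem holds with a polynomial exponent after inverting $v_h$. We deduce a bound of the same form for all elements of the stable stems with non-zero image in $L_2^f\mathbb{S}$. The proof combines a circle action on Smith's finite complexes with the power operations behind the May nilpotence conjecture.
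\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be a prime. Nishida's proof that the positive stable stems are nilpotent \cite{Nishida} comes with bounds on the exponent of nilpotence. The far more general theorem of Devinatz, Hopkins, and Smith \cite{DHS} is stated without such bounds. Its quantitative content is measured by the function
$$g(t)=\text{the largest Adams-Novikov filtration of a non-zero element of } \pi_{\le t}(\Sph).$$

\begin{thm}[Devinatz-Hopkins-Smith, Hopkins-Smith; see \cite{Mathew}]
We have $g(t)=o(t)$.
\end{thm}

The following prediction, recorded in \cite[\S 2]{Burklund}, arose from heuristics related to the telescope conjecture.

\begin{cnj*}[Hopkins-Smith]
We have $g(t)=t^{1/2+o(1)}$.
\end{cnj*}

Even a bound $g(t)=O(t^{1-\varepsilon})$ would make the exponent in Nishida's theorem polynomial in the degree. Since the conjecture comes from the study of periodic families, one is led to the following question.

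\begin{qst}\label{MainQuestion}
Do $v_h$-periodic families obey a power-saving bound on their Adams-Novikov filtration?
\end{qst}

The families that are visible $K(h)$-locally cause no trouble. They lie below a horizontal line, by the Hopkins-Ravenel theorem \cite[Chapter 8]{Ravenel}, and explicit lines are known for the fixed points of finite subgroups of the stabilizer group at $p=2$ \cite{DLS}. But at every height $h\ge2$ there are other families, since Burklund, Hahn, Levy, and Schlank have disproved the telescope conjecture \cite{BHLS}. Their expected structure is described in \cite{MRS}. To our knowledge, no power-saving bound for them was available at any height $h\ge2$.

We answer Question \ref{MainQuestion} at all heights. Let $I$ denote the fiber of the unit $\Sph\to MU$, and let $I^s_t$ denote the $t$-skeleton of $I^{\wedge s}$. A class in $\pi_*(Y)$ has Adams-Novikov filtration at least $s$ if it lifts to $I^{\wedge s}\wedge Y$. For a finite spectrum $F$ of type $h$, we write $v^{-1}F$ for the telescope of a $v_h$-self map $v$.

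\begin{thm}\label{MainTheorem}
For each $h\ge1$ there is an $\varepsilon=\varepsilon(p,h)>0$ with the following property. For every finite spectrum $F$ of type $h$ there is a constant $C$ such that the composite
$$I^s_t\wedge F\longrightarrow F\longrightarrow v^{-1}F$$
is null whenever $t\ge1$ and $s\ge Ct^{1-\varepsilon}$. Moreover, $C$ can be chosen so that, for every connective spectrum $Y$ and every $t\ge1$, each class in $\pi_t(F\wedge Y)$ of Adams-Novikov filtration at least $Ct^{1-\varepsilon}$ is killed by a power of $v$.
\end{thm}

\begin{cor}\label{NilpotenceCor}
For each $h\ge1$ there is a number $\gamma=\gamma(p,h)$, and for each $F$ of type $h$ a constant $C$, with the following property. Let $Z$ be a finite spectrum with cells in dimensions at most $d$, where $d\ge1$. Let $Y$ be connective, and let $f:Z\to Y$ be a map that is null in $MU\wedge Y$. Then $f^{\wedge N}\wedge v^{-1}F$ is null for all $N\ge Cd^{\gamma}$.

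In particular, if $R$ is a connective ring spectrum and $x\in\pi_d(R)$ has zero image in $MU_d(R)$, then $x^N$ annihilates $R\wedge v^{-1}F$.
\end{cor}

At the first height where the telescope conjecture fails, we can remove the complex $F$ and obtain a statement about the stable stems. Let $L_2^f$ denote the finite localization away from the spectra of type at least $3$.

\begin{thm}\label{StemsTheorem}
There are constants $C$ and $\varepsilon>0$, depending only on $p$, such that for $t\ge1$ every element of $\pi_t(\Sph)$ of Adams-Novikov filtration at least $Ct^{1-\varepsilon}$ maps to zero in $\pi_t(L_2^f\Sph)$. The same holds, with the same constants, for every connective spectrum in place of $\Sph$.
\end{thm}

\begin{rmk}
For $h\ge2$, the function $Ct^{1-\varepsilon}$ in Theorem \ref{MainTheorem} cannot be replaced by a constant. If a single $s$ worked for all $t$, then $I^{\wedge s}\wedge v^{-1}F\to v^{-1}F$ would be phantom. A composite of two phantom maps is null, so $v^{-1}F$ would lie in the thick ideal generated by $MU\wedge v^{-1}F$. It would therefore be $E(h)$-local, contrary to \cite{BHLS}.
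\end{rmk}

Here is the strategy. Smith's construction gives finite complexes $M$, of dimension $O(n^3)$, whose Adams-Novikov $E_2$-pages have vanishing lines of slope $O(1/n)$. By the thick subcategory theorem, $v^{-1}F$ can be built from spectra of the form $M\wedge Z$. In Section \ref{SmithSection} we show that it suffices to do this in a number of steps that is polynomial in $n$.

Our tool is the mechanism behind the May nilpotence conjecture: a power operation of weight $p$ lowers $p$-adic valuations by one. Mathew, Naumann, and Noel \cite{MNN} used this to show that torsion in a $K(h)$-local $\mathbb{E}_\infty$-ring is nilpotent, and Carmeli, Schlank, and Yanovski \cite{CSY} constructed such an operation $T(h)$-locally. Hahn \cite{Hahn} studied how much of the mechanism survives in an $\mathbb{E}_m$-algebra. We keep the full $\mathbb{E}_\infty$-structure, but we record what each operation costs. Suppose that an endomorphism of the $T(h)$-local sphere factors through an object built from $M$. We show in Section \ref{PowerSection} that lowering its valuation by one multiplies the number of steps by at most a constant.

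We therefore need an endomorphism of valuation $O(\log n)$ to start from. The evident candidate is the Euler characteristic of $M$, but its valuation is at least a constant multiple of $(\log n)^2$. The main new ingredient is a better candidate, found in Section \ref{LensSection}. It comes from a circle action on $M$ and a relation in the stable cohomotopy of lens spaces. Theorem \ref{MainTheorem} and Corollary \ref{NilpotenceCor} are deduced in Section \ref{CurveSection}, and Theorem \ref{StemsTheorem} in Section \ref{HeightTwoSection}.

We do not prove the Hopkins-Smith conjecture. Our $\varepsilon$ is small, our lower bound for it deteriorates as $h$ grows, and the proof uses the nilpotence theorem as a qualitative input. Two questions remain.

\begin{qst}
Can $\varepsilon$ in Theorem \ref{MainTheorem} be chosen independently of $h$? Can it be any number less than $1/2$?
\end{qst}

\begin{qst}
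Does Theorem \ref{StemsTheorem} hold for $L_h^f$ when $h\ge3$?
\end{qst}

\begin{rmk}
All spectra are implicitly $p$-local. A finite spectrum is \emph{even} if it has cells only in even dimensions, and $DZ$ denotes the dual of $Z$.
\end{rmk}

\section{Complexes with a vanishing line}\label{SmithSection}

Let $P$ denote the Hopf algebra of reduced powers. At $p=2$, this means the quotient of the Steenrod algebra by the ideal generated by $Sq^1$, with $P^m=Sq^{2m}$. Let $P(m)\subset P$ be generated by $P^1,P^p,\dots,P^{p^m}$, and let $P^i_j$ be the Milnor basis element dual to $\xi_j^{p^i}$. We use the following freeness criterion \cite{AM,MP,MW}.

\begin{thm*}[Adams-Margolis, Moore-Peterson, Miller-Wilkerson]
A finite graded $P(m)$-module is free if it is free over $\mathbb{F}_p[P^i_j]/(P^i_j)^p$ for all $i<j$ with $i+j\le m+1$.
\end{thm*}

The next construction is due to J.~H.~Smith; see \cite{HS} and \cite[Appendix C]{Ravenel}. We give the details because we need to know the size of the result.

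\begin{cnstr}\label{SmithConstruction}
Fix an integer $k\ge2$, and set
$$n=p^k,\qquad \ell=(p-1)\,\frac{n(n+1)}{2},\qquad \Delta=2(n-1)\ell<pn^3.$$
Consider the partition $((p-1)n,(p-1)(n-1),\dots,p-1)$ of $\ell$. For $1\le b\le p-1$, the box in row $i$ and column $(p-1)(u-1)+b$ has hook length $p(n+2-i-u)-b$, which is prime to $p$. Dividing the Young symmetrizer by the product of the hook lengths therefore gives an idempotent $e\in\mathbb{Z}_{(p)}[\Sigma_\ell]$. The partition has $n$ rows. So, for a finite free $\mathbb{Z}_{(p)}$-module $Q$,
\begin{equation}\label{rank}
e \text{ acts as zero on } Q^{\otimes \ell} \text{ if and only if } \operatorname{rank}(Q)<n.
\end{equation}
This is classical after rationalization. Since $e$ is idempotent, it also holds over $\mathbb{Z}_{(p)}$ and over $\mathbb{F}_p$.

Let $V=\Sigma^\infty_+\mathbb{CP}^{n-1}$, and let $M=eV^{\wedge\ell}$ be the summand split off by $e$. It is a non-zero even finite spectrum, with cells in dimensions between $0$ and $\Delta$.
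\end{cnstr}

\begin{lem}\label{Freeness}
The module $H^*(M;\mathbb{F}_p)$ is free over $P(k-2)$.
\end{lem}

\begin{proof}
Suppose $i<j$ and $i+j\le k-1$. Since $i<j$, there is a sub-Hopf algebra $B\subset P$ dual to $\mathbb{F}_p[\xi_j]/(\xi_j^{p^{i+1}})$. It is free over $\mathbb{F}_p[P^i_j]/(P^i_j)^p$, so it suffices to prove freeness over $B$.

The element dual to $\xi_j^b$ acts on $H^*(V)=\mathbb{F}_p[x]/x^n$ by $x^c\mapsto\binom{c}{b}x^{c+b(p^j-1)}$. Take $c=p^{i+1}-1$. Then $\binom cb\ne0$ modulo $p$ for all $0\le b\le c$, and $cp^j<n$. Hence $x^c$ generates a free $B$-module. As $B$ is self-injective, $H^*(V)=Q\oplus Q'$ with $Q$ free and $\dim Q'<n$. It follows that $H^*(V)^{\otimes\ell}$ is the sum of $(Q')^{\otimes\ell}$ and a free $B$-module, and that this decomposition is preserved by $\Sigma_\ell$. By (\ref{rank}), $e$ kills the first summand. So $H^*(M)$ is a summand of a free $B$-module.
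\end{proof}

\begin{lem}\label{Line}
Let $Y$ be a finite spectrum whose cells have dimensions of a single parity, all at least $-b$, where $b\ge0$. Suppose that $H^*(Y;\mathbb{F}_p)$ is free over $P(k-2)$. If $\sigma>2b/n$, then
$$\pi_0(I^{\wedge\sigma}\wedge Y)\longrightarrow\pi_0(I^{\wedge(\sigma-1)}\wedge Y)$$
is zero.
\end{lem}

\begin{proof}
The inclusion $P(k-2)\subset P$ is an isomorphism in degrees below $2p^{k-1}(p-1)$, and so in degrees below $n$. Let $Q$ be a $P$-module that is free over $P(k-2)$ and starts in degree $d$. The free $P$-module on a $P(k-2)$-basis of $Q$ surjects onto $Q$. The kernel is again free over $P(k-2)$, and it starts in degree at least $d+n$. Iterating, we find that $\mathrm{Ext}^{s,u}_P(H^*Y,\mathbb{F}_p)=0$ for $u<sn-b$.

The Adams-Novikov $E_2$-page of $Y$ vanishes in the same range. Indeed, in each internal degree the cobar complex of $BP_*(Y)$ consists of finitely generated free $\mathbb{Z}_{(p)}$-modules, so it is enough to check this modulo $p$. The comodule $BP_*(Y)/p$ has a filtration, finite in each degree, whose quotients are non-negative suspensions of $H_*(Y;\mathbb{F}_p)$. These quotients are comodules over $BP_*BP/(p,v_1,v_2,\dots)$, which is the dual of $P$.

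Since $n-1\ge n/2$, the $E_2$-page vanishes in stem $0$ and all filtrations $s\ge\sigma$. Write $Y_s=I^{\wedge s}\wedge Y$, and let $y\in\pi_0(Y_s)$ with $s\ge\sigma$. The image of $y$ in $\pi_0(MU\wedge Y_s)$ is a $d_1$-cycle, hence a $d_1$-boundary. So $y$ lifts to $Y_{s+1}$ after subtracting a class that maps to zero in $Y_{s-1}$. By induction, the image of $\pi_0(Y_\sigma)$ in $\pi_0(Y_{\sigma-1})$ comes from $\pi_0(Y_s)$ for every $s\ge\sigma$. These groups vanish for large $s$, because $I$ is $1$-connective.
\end{proof}

\begin{dfn}
Let $\iota:X\to\Sph$ denote the fiber of the unit map $\Sph\to\End(M)=DM\wedge M$. It depends on $k$.
\end{dfn}

The unit map is split injective on homology. Hence $X$ has cells only in odd dimensions, between $-\Delta-1$ and $\Delta-1$. The following is a quantitative form of the argument that vanishing lines are generic \cite{HPS}.

\begin{prop}\label{Factorization}
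Suppose $t,N\ge1$ and $s\ge 2t/n+N(\Delta+2)$. Then the map $I^s_t\to\Sph$ factors through $\iota^{\wedge N}:X^{\wedge N}\to\Sph$.
\end{prop}

\begin{proof}
The cells of $I^s_t$ have dimensions of a single parity. Put $Z_i=D(I^s_t)\wedge X^{\wedge i}$. The inclusion of the skeleton is a class $\phi_0\in\pi_0(I^{\wedge s}\wedge Z_0)$. For $0\le i\le N$ we construct classes $\phi_i\in\pi_0(I^{\wedge(s-i)}\wedge Z_i)$, all with the same image in $\pi_0(Z_0)$. The class $\phi_N$ then gives the factorization.

Suppose $\phi_i$ is given, with $i<N$, and consider the cofiber sequence
$$Z_{i+1}\longrightarrow Z_i\longrightarrow \End(M)\wedge Z_i.$$
The third term has cells of a single parity, in dimensions at least $-t-N(\Delta+1)$. Its cohomology is free over $P(k-2)$ by Lemma \ref{Freeness}. Since $s-i>2(t+N(\Delta+1))/n$, Lemma \ref{Line} shows that $\phi_i$ maps to zero in $\pi_0(I^{\wedge(s-i-1)}\wedge\End(M)\wedge Z_i)$. The image of $\phi_i$ in $\pi_0(I^{\wedge(s-i-1)}\wedge Z_i)$ therefore lifts to a class $\phi_{i+1}$.
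\end{proof}

\section{A relation on lens spaces}\label{LensSection}

In this section, a $G$-spectrum is a Borel $G$-spectrum, that is, a functor from $BG$ to spectra. For finite $G$, a finite $G$-set $T$ determines a class $[T]\in\pi^0(BG_+)$, which we regard as an endomorphism of the $G$-spectrum $\Sph$ with trivial action. This construction is additive in $T$, and it commutes with pullback along group homomorphisms.

Let $\lambda^m$ be the character $z\mapsto z^m$ of $S^1$. Let $S^1$ act on $\mathbb{CP}^{n-1}$ through $\lambda^1\oplus\cdots\oplus\lambda^n$. The diagonal action on $V^{\wedge\ell}$ commutes with $\Sigma_\ell$, so $M$ becomes an $S^1$-spectrum. Kuhn and Lloyd \cite{KL} used Smith's construction equivariantly in this way, for finite groups.

Let $q$ be the least common multiple of $1,\dots,n$; its $p$-adic valuation is $k$. Let $W$ be the sum of $(n-1)\ell$ copies of $\lambda^q$, which has real dimension $\Delta$.

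\begin{lem}\label{Euler}
The inclusion $a_W:S^0\to S^W$ factors through $M$ as a map of $S^1$-spectra.
\end{lem}

\begin{proof}
The action on $\mathbb{CP}^{n-1}$ has $n$ isolated fixed points. Their inclusion is a map $j:V_0\to V$, where $V_0$ is a sum of $n$ copies of $\Sph$ with trivial action. The tangent space at each fixed point is a sum of $n-1$ characters $\lambda^m$ with $0<|m|<n$. For each such $m$ there is an equivariant map $S^{\lambda^m}\to S^{\lambda^q}$ that fixes $0$ and $\infty$, namely a power of $z$ or of $\bar z$. Let $U$ be the sum of $n-1$ copies of $\lambda^q$. Collapsing onto disjoint invariant discs around the fixed points, and then applying these maps, gives
$$\rho:V\longrightarrow V_0\wedge S^{U}\qquad\text{with}\qquad\rho j=1\wedge a_U.$$
Hence $\rho^{\wedge\ell}j^{\wedge\ell}=1\wedge a_W$, as maps from $V_0^{\wedge\ell}$ to $V_0^{\wedge\ell}\wedge S^W$.

By (\ref{rank}), $e$ acts on the sum of spheres $V_0^{\wedge\ell}$ by a non-zero idempotent matrix. Choose maps $\alpha:\Sph\to V_0^{\wedge\ell}$ and $\pi:V_0^{\wedge\ell}\to\Sph$ with $\pi e\alpha=1$. Since $j^{\wedge\ell}$ commutes with $e$,
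$$(\pi\wedge1)\,\rho^{\wedge\ell}\,e\,j^{\wedge\ell}\,\alpha=(\pi\wedge 1)(1\wedge a_W)\,e\,\alpha=a_W.$$
The map $e$ on the left factors through $M$.
\end{proof}

To make use of Lemma \ref{Euler}, we need an endomorphism of $\Sph$ that extends over $S^W$ and is not very divisible by $p$. The point of the next lemma is that the exponent $r-1$ need only be logarithmic in the dimension.

\begin{lem}\label{Lens}
Let $\Gamma$ be cyclic of order $p^r$, and let $\Gamma'$ be its subgroup of index $p$. Let $\Lambda$ be a connected finite complex of dimension less than $\Delta$, where $\Delta\le p^{r-1}$. Then the class
$$p^{r-1}\bigl(p-[\Gamma/\Gamma']\bigr)\in\pi^0(B\Gamma_+)$$
pulls back to zero along every map $c:\Lambda\to B\Gamma$.
\end{lem}

\begin{proof}
Since $\Gamma$ is abelian, $\Sigma^\infty_+B\Gamma$ is a ring spectrum. Regard $c$ as an element of the cohomology ring $[\Sigma^\infty_+\Lambda,\Sigma^\infty_+B\Gamma]$. Its $m$th power is the composite of $c$ with the map induced by $m:\Gamma\to\Gamma$. The element $c-1$ vanishes on the $0$-skeleton of $\Lambda$, so $(c-1)^\Delta=0$. Thus $c$ is a root of the polynomial
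$$\Phi(y)=(y^{p^{r-1}}-1)(y-1)^{\Delta-1}=\sum_m\Phi_my^m.$$
Recall that $\Delta$ is even, so $\Phi_0=1$. Also, $\Phi$ has degree less than $p^r$.

Let $T_m$ be the set $\Gamma$, on which $\gamma\in\Gamma$ acts as translation by $m\gamma$. Then $c^*[T_m]=[T_1]\circ c^m$. Composition with $[T_1]:\Sigma^\infty_+B\Gamma\to\Sph$ is additive, so $\sum_m\Phi_m[T_m]$ pulls back to zero.

It remains to identify this element of the Burnside ring, which we do by counting fixed points. The subgroup of order $p^j$ has $p^r$ fixed points on $T_m$ if $p^j$ divides $m$, and none otherwise. Its fixed point count on $\sum_m\Phi_mT_m$ is therefore
$$p^r\sum_{p^j\mid m}\Phi_m.$$
For $j<r$ this is zero, because $y^{p^j}-1$ divides $\Phi$. For $j=r$ it is $p^r\Phi_0=p^r$. These are also the fixed point counts of $p^{r-1}(p-[\Gamma/\Gamma'])$.
\end{proof}

\begin{prop}\label{Relation}
Let $A\subset S^1$ be the subgroup of order $p^{4k+2}$, and let $A'\subset A$ have index $p$. Then
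$$\beta=p^{3k+1}\bigl(p-[A/A']\bigr):\Sph\longrightarrow\Sph$$
factors through $M$ as a map of $A$-spectra.
\end{prop}

\begin{proof}
The group $A$ acts on the unit sphere $S(W)$ through a free action of its quotient $\Gamma$ of order $p^{3k+2}$. The class $\beta$ is pulled back from the class of Lemma \ref{Lens}, with $r=3k+2$. We have $\Delta<p^{3k+1}$, so the lemma applies to the lens space $S(W)/\Gamma$. The composite $S(W)_{hA}\to BA\to B\Gamma$ factors through this lens space, so $\beta$ vanishes on $S(W)_{hA}$. By the cofiber sequence
$$S(W)_+\longrightarrow S^0\xrightarrow{\ a_W\ }S^W,$$
the map $\beta$ factors through $a_W$. Now apply Lemma \ref{Euler}.
\end{proof}

\section{Power operations and their cost}\label{PowerSection}

Fix a height $h\ge1$. In this section we work in the category $\Sp_{T(h)}$ of $T(h)$-local spectra, with unit $\one$. Smash products and homotopy orbits are formed there. A finite spectrum $F$ of type $h$ localizes to $v^{-1}F$, which is a compact object of $\Sp_{T(h)}$, and we continue to denote it by $F$.

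\begin{thm*}[Kuhn \cite{Kuhn}]
For every finite group $G$ and every $G$-object $Z$ of $\Sp_{T(h)}$, the norm map $Z_{hG}\to Z^{hG}$ is an equivalence.
\end{thm*}

\begin{cnstr}
Let $\beta$ be an endomorphism of the $G$-object $\one$ with trivial action. Its \emph{integral} $\int_G\beta\in\pi_0(\one)$ is the composite
$$\one\longrightarrow\one^{hG}\xrightarrow{\ \beta\ }\one^{hG}\xleftarrow{\ \simeq\ }\one_{hG}\longrightarrow\one.$$
By naturality of the norm, if $\beta$ factors through a $G$-object $Z$, then $\int_G\beta$ factors through $Z_{hG}$. We write $|BG|=\int_G1$.

For $z\in\pi_0(\one)$, the smash power $z^{\wedge p}$ is a $C_p$-equivariant endomorphism of $\one$. Following \cite[\S4.3]{CSY}, up to a sign, we define
$$\theta(z)=\int_{C_p}z^{\wedge p}-|BC_p|\,z.$$
The same definitions make sense for $K(h)$-local modules over Morava $E$-theory $E_h$.
\end{cnstr}

We use the following facts.
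\begin{enumerate}
\item For $K\subset G$ we have $\int_G[G/K]=|BK|$. The map $\pi_0(\one)\to\pi_0(E_h)$ commutes with integration and with $\theta$ \cite[\S\S2--4]{CSY}.
\item If $K$ is an abelian $p$-group, then $|BK|=|K|^{h-1}$ in $\pi_0(E_h)$. This follows from Hopkins-Kuhn-Ravenel character theory; see \cite[\S2.2]{CSYHeight}.
\item An element of $\pi_0(\one)$ is a unit if its image in $\pi_0(E_h)$ is a unit. This is a consequence of the nilpotence theorem \cite[\S\S4.4, 5.1]{CSY}.
\end{enumerate}

For an integer $m\ge0$, the class $m^{\wedge p}$ is represented by the $C_p$-set $\{1,\dots,m\}^p$. This set has $m$ fixed points and $(m^p-m)/p$ free orbits, so (1) gives
\begin{equation}\label{theta}
\theta(m)=\frac{m^p-m}{p}.
\end{equation}
Thus $\theta$ takes a positive multiple of $p$ to a positive integer whose valuation is smaller by exactly one.

We now introduce the bookkeeping. Recall the map $\iota:X\to\Sph$ of Section \ref{SmithSection}.

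\begin{dfn}
For $Z\in\Sp_{T(h)}$, let $\exp(Z)$ be the least $N$ for which $\iota^{\wedge N}\wedge Z$ is null, or $\infty$ if there is none.
\end{dfn}

This is the usual exponent of nilpotence of $Z$ with respect to the ring $\End(M)$, as in \cite{Mathew}. It is subadditive in cofiber sequences. It does not increase on passing to retracts or on smashing with another object, and the exponent of a finite sum is the maximum of the exponents. Since $M$ is an $\End(M)$-module, $\exp(M)\le1$.

\begin{lem}\label{Orbits}
Let $F$ be a finite spectrum of type $h$. There is a constant $\kappa\ge1$, depending on $F$ but not on $k$, such that every $C_p$-object $Z$ of $\Sp_{T(h)}$ satisfies
$$\exp(Z_{hC_p}\wedge F)\le\kappa\cdot\exp(Z\wedge F).$$
\end{lem}

\begin{proof}
Give $F$ the trivial $C_p$-action. Equivariant maps from $F$ to $Z$ are the same as maps from $F$ to $Z^{hC_p}\simeq Z_{hC_p}$. Homotopy orbits preserve colimits, so $F$ is compact as a $C_p$-object.

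Give $EC_p$ its cell structure with one free cell in each dimension. Then $F$ is the colimit of the objects $(EC_p^{(i)})_+\wedge F$. By compactness, it is a retract of one of them, say the one with $i=\kappa-1$. It follows that $Z_{hC_p}\wedge F$ is a retract of
$$\bigl((EC_p^{(\kappa-1)})_+\wedge Z\wedge F\bigr)_{hC_p}.$$
This object has a filtration with $\kappa$ layers, each a suspension of $Z\wedge F$.
\end{proof}

\begin{thm}\label{Polynomial}
There is a number $c=c(p,h)$ with the following property. For each finite spectrum $F$ of type $h$ there is a constant $C$ such that, for all $k\ge2$,
$$\exp(F)\le Cn^c,\qquad\text{where } n=p^k.$$
\end{thm}

\begin{proof}
It suffices to treat one $F$. Any other $F'$ of type $h$ lies in the thick subcategory generated by $F$ \cite{HS}, so $\exp(F')$ is at most $\exp(F)$ times a constant independent of $k$.

For $z\in\pi_0(\one)$, let $\cost(z)$ be the minimum of $\exp(Z\wedge F)$ over all factorizations of $z$ as $\one\to Z\to\one$. Given such a factorization, $z^{\wedge p}$ factors equivariantly through $Z^{\wedge p}$. Hence $\theta(z)$ factors through $(Z^{\wedge p})_{hC_p}\vee Z$. We have $\exp(Z^{\wedge p}\wedge F)\le\exp(Z\wedge F)$, so Lemma \ref{Orbits} gives
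\begin{equation}\label{step}
\cost(\theta(z))\le\kappa\cdot\cost(z).
\end{equation}

Now take $z=\int_A\beta$, with $A$ and $\beta$ as in Proposition \ref{Relation}. Then $z$ factors through $M_{hA}$. We can form $M_{hA}$ by taking homotopy $C_p$-orbits $4k+2$ times, along the composition series of $A$. Lemma \ref{Orbits} therefore shows that $\cost(z)\le\kappa^{4k+2}$.

By facts (1) and (2), the image of $z$ in $\pi_0(E_h)$ is the positive integer
$$p^{3k+1}\bigl(p\,|A|^{h-1}-|A'|^{h-1}\bigr)=p^{3k+1}\,p^{(4k+1)(h-1)}\,(p^h-1).$$
Its valuation is $\nu=3k+1+(4k+1)(h-1)$, which is at most $h(4k+1)$. By (1) and (\ref{theta}), the $\nu$-fold iterate $\theta^\nu(z)$ maps to an integer prime to $p$. By (3), it is a unit in $\pi_0(\one)$. So $\one$ is a retract of every object through which $\theta^\nu(z)$ factors. Using (\ref{step}), we conclude that
$$\exp(F)\le\cost(\theta^\nu(z))\le\kappa^{4k+2+\nu}\le\kappa^{5(h+1)k}.$$
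The right side is $n^c$ with $c=5(h+1)\log_p\kappa$.
\end{proof}

\section{The vanishing curve}\label{CurveSection}

We now combine Theorem \ref{Polynomial} with Proposition \ref{Factorization}.

\begin{lem}\label{Optimize}
Let $\phi:Y\to Y'$ be a map of spectra. Suppose there are constants $C$ and $c\ge0$ such that, for every $k\ge2$, the map $\iota^{\wedge N}\wedge\phi$ is null for some $N$ with $1\le N\le Cn^c$. Then there is a constant $C'$ such that the composite $I^s_t\wedge Y\to Y\to Y'$ is null whenever $t\ge1$ and $s\ge C't^{1-1/(c+4)}$.
\end{lem}

\begin{proof}
Choose the least $k\ge2$ for which $n=p^k\ge t^{1/(c+4)}$. Then $n\le p^2t^{1/(c+4)}$. Since $\Delta+2\le 2pn^3$, we have
$$2t/n+N(\Delta+2)\le 2t/n+2pC\,n^{c+3}\le C't^{(c+3)/(c+4)}$$
for a constant $C'$ independent of $t$. Now apply Proposition \ref{Factorization}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
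Theorem \ref{Polynomial} verifies the hypothesis of Lemma \ref{Optimize} for the map $F\to v^{-1}F$. This proves the first statement, with $\varepsilon=1/(c+4)$.

For the second, suppose that the cells of $F$ have dimensions at least $-b$, where $b\ge0$. A class in $\pi_t(F\wedge Y)$ of filtration at least $s$ lifts to $I^{\wedge s}\wedge F\wedge Y$. By connectivity, it lifts further to $I^s_{t+b}\wedge F\wedge Y$. If $s\ge C(t+b)^{1-\varepsilon}$, it therefore maps to zero in $v^{-1}F\wedge Y$. It remains only to replace $C$ by $C(1+b)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{NilpotenceCor}]
The map $f$ lifts to $I\wedge Y$, and by connectivity to $I^1_d\wedge Y$. So $f^{\wedge N}$ factors through $I^N_{Nd}\wedge Y^{\wedge N}$. By Theorem \ref{MainTheorem}, the map $I^N_{Nd}\wedge F\to v^{-1}F$ is null once $N\ge C(Nd)^{1-\varepsilon}$, that is, once $N\ge C^{1/\varepsilon}d^{1/\varepsilon-1}$. As $I^N_{Nd}$ is finite, this map is the $T(h)$-localization map composed with $I^N_{Nd}\wedge F\to F$. Hence $I^N_{Nd}\wedge v^{-1}F\to v^{-1}F$ is null too, and so is $f^{\wedge N}\wedge v^{-1}F$. For the last assertion, take $f=x$ and compose with the multiplication of $R$.
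\end{proof}

\section{The sphere at height two}\label{HeightTwoSection}

To pass from finite complexes of types $1$ and $2$ to the sphere, we must know how many powers of $v_1$ are needed to kill a map that vanishes in the telescope. This follows from the known structure of the Adams spectral sequence of the Moore spectrum.

Let $v$ be the Adams self map of $\Sph/p$. It has degree $|v|$ and Adams filtration $|v|/(2p-2)$. The following theorem rests on work of Miller \cite{Miller} and Mahowald \cite{Mahowald}. It is the statement that $\Sph/p$ has a $v_1$-banded vanishing line in the sense of \cite[\S\S13--15]{BHS}, together with the telescope conjecture at height one.

\begin{thm*}[Miller, Mahowald, Burklund-Hahn-Senger]
There are constants $\mu<1/(2p-2)$, $c_0$, and $r$ with the following property. Suppose that
\begin{equation}\label{band}
u\ge c_0\qquad\text{and}\qquad\mu u+c_0\le s\le \frac{u}{2p-2}-c_0.
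\end{equation}
Then the subgroup of $\pi_u(\Sph/p)$ of Adams filtration at least $s$ maps bijectively to $\pi_u(v^{-1}\Sph/p)$. Furthermore, every non-zero Adams differential with target in stem $u$ and filtration at least $s$ has length at most $r$.
\end{thm*}

\begin{lem}\label{Torsion}
There is an integer $C$ with the following property. Let $Z$ be a finite spectrum with cells in dimensions between $-t$ and $t$, and let $f:Z\to\Sph/p$ be null in $v^{-1}\Sph/p$. Then $v^bf$ is null for $b=C(t+1)$.
\end{lem}

\begin{proof}
Let $K_s$ be the canonical mod $p$ Adams tower of $\Sph/p$, and let $G_s$ be the fiber of $K_s\to v^{-1}\Sph/p$. We claim that $G_s\to G_{s-r}$ is zero on $\pi_u$ if both $(u,s)$ and $(u+1,s-r)$ satisfy (\ref{band}).

Indeed, the image in $\pi_u(K_s)$ of a class in $\pi_u(G_s)$ maps to zero in $\pi_u(\Sph/p)$, by the injectivity in the theorem. By the bound on the lengths of differentials, it already maps to zero in $\pi_u(K_{s-r})$. Finally, $\pi_u(G_{s-r})\to\pi_u(K_{s-r})$ is injective, by the surjectivity in stem $u+1$. This proves the claim.

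Put $m=b|v|$ and $s=\lfloor (m-t)/(2p-2)-c_0\rfloor$. The map $v^bf:\Sigma^mZ\to\Sph/p$ has Adams filtration at least $s$ and is null in the telescope, so it lifts to $G_s$. Since $\mu<1/(2p-2)$, we can choose $C$, independently of $t$, so that (\ref{band}) holds for all pairs $(u,s')$ with
$$m-t\le u\le m+t+1\qquad\text{and}\qquad s-r(2t+1)\le s'\le s.$$
The cells of $\Sigma^mZ$ occupy at most $2t+1$ dimensions. Applying the claim once for each of them shows that the lift becomes null in $G_{s-r(2t+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{StemsTheorem}]
For a spectrum $Z$, let $\exp_2(Z)$ be the least $N$ for which $\iota^{\wedge N}\wedge L_2^fZ$ is null. This is subadditive in cofiber sequences. Moreover, if $\iota^{\wedge N}\wedge Z$ factors through a spectrum $Z'$, then
\begin{equation}\label{through}
\exp_2(Z)\le N+\exp_2(Z').
\end{equation}
Call a function of $n=p^k$ \emph{polynomial} if it is bounded by a polynomial in $n$. We show that $\exp_2(\Sph)$ is polynomial.

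Let $F$ be the cofiber of $v$. It has type $2$, so $L_2^fF$ is its $v_2$-telescope. By Theorem \ref{Polynomial} at height $2$, the function $\exp_2(F)$ is polynomial.

By Theorem \ref{Polynomial} at height $1$, there is a polynomial $N$ for which
$$\iota^{\wedge N}\wedge\Sph/p:X^{\wedge N}\wedge\Sph/p\longrightarrow\Sph/p$$
is null in $v^{-1}\Sph/p$. The dimensions of the cells of the source have absolute value at most $N(\Delta+1)+1$. By Lemma \ref{Torsion}, the map is killed by $v^b$ for a polynomial $b$. It therefore factors through a desuspension of the cofiber of $v^b$, which is built from $b$ suspensions of $F$. By (\ref{through}), the function $\exp_2(\Sph/p)\le N+b\cdot\exp_2(F)$ is polynomial.

The composite of the unit $\Sph\to\End(M)$ with the trace is multiplication by the rank of $H_*(M)$, so this rank annihilates $\iota$. The rank is non-zero and at most $n^\ell=p^{k\ell}$, so $p^{k\ell}\iota=0$. Hence $\iota$ factors through $\Sigma^{-1}\Sph/p^{k\ell}$, and
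$$\exp_2(\Sph)\le1+k\ell\cdot\exp_2(\Sph/p).$$
This is polynomial, as claimed.

Lemma \ref{Optimize}, applied to $\Sph\to L_2^f\Sph$, now gives constants $C$ and $\varepsilon>0$ such that $I^s_t\to L_2^f\Sph$ is null for $s\ge Ct^{1-\varepsilon}$. If $Y$ is connective, a class in $\pi_t(Y)$ of filtration at least $s$ lifts to $I^s_t\wedge Y$. It therefore maps to zero in $L_2^f\Sph\wedge Y\simeq L_2^fY$.
\end{proof}

\end{document}
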